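# Rapaport's problem and the failure of stable range for 2-complexes and 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n>d\ge2$ and all large $m$, we construct a group of rank $d$ that has a presentation with $n$ generators and $m$ relators, while every presentation with fewer generators has at least $m+d-2$ relators. This is optimal up to the constant 2, and it answers a question of Rapaport and Gruenberg recently raised again by Michalak. The same method gives a finitely presented group over which stably free modules, finite 2-complexes and closed 4-manifolds have no stable range. It also shows that stably diffeomorphic closed 4-manifolds can need arbitrarily many stabilisations even to become homotopy equivalent.

## 1. Introduction

### Generators versus relators

The *rank* of a group is its least number of generators. Its *deficiency* is the largest value of (generators − relators) over finite presentations. In his study of Morse functions, Michalak [Mi, §4.2] defines invariants $\Omega_k(G)$ that are finite exactly when the deficiency is attained on $k$ generators. He asks whether this always happens for $k=\operatorname{rank}G$.

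The question goes back to Rapaport [Ra] and Gruenberg [Gr]. Rapaport proved positive results for special classes, including one-relator groups, and Lubotzky [Lu] proved the profinite analogue. A shortfall of one is implicit in work on one-relator groups with centre: some two-generator stem products of infinite cyclic groups have deficiency one but are not one-relator groups [Co, Me]. I know of no earlier example with a larger shortfall, and none in which the numbers of generators and relators cannot be minimised simultaneously.

There is a universal upper bound, due essentially to B. H. Neumann. Suppose that $G=\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$ is generated by $d$ elements $y_j=v_j(x)$, and that $x_i=w_i(y)$. Then the $m+d$ words $r_i(w(y))$ and $y_j^{-1}v_j(w(y))$ present $G$ on the $y_j$.

**Theorem A.** *Let $n>d\ge2$. For every sufficiently large $m$ there is a group $G$ of rank $d$ that has a presentation with $n$ generators and $m$ relators, such that every presentation of $G$ with fewer than $n$ generators has at least $m+d-2$ relators.*

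This has three consequences.

- Presentations on $\operatorname{rank}G$ generators miss the deficiency by at least $n-2$, even for two-generator groups. Moreover $\Omega_k(G)=\infty$ for all $k<n$.
- In every rank $d\ge3$ there are groups for which no presentation minimises both the number of generators and the number of relators.
- Neumann's bound is sharp to within 2.

### Cancellation

A stably free $\mathbb ZG$-module is stabilised by adding $\mathbb ZG$, a 2-complex by wedging with $S^2$, and a 4-manifold by connected sum with $S^2\times S^2$. We say that there is a *stable range* over $G$ if stably equivalent objects of the same, sufficiently large, rank or Euler characteristic are equivalent.

For finite $G$ there is a stable range in all three settings, by work of Swan, Browning and Hambleton–Kreck; see [Ni, §1.1] and [HK]. Here 4-manifolds are considered up to homeomorphism. For 4-manifolds with certain infinite fundamental groups, see Crowley–Sixt [CS] and Hambleton [Ha].

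The strongest negative results I know are the following. Nicholson [Ni] showed that cancellation for modules and 2-complexes can fail at any prescribed level, using a group that depends on the level. He also found an infinitely generated group with no stable range for modules. Kreck–Schafer [KS] found stably diffeomorphic 4-manifolds that are not homotopy equivalent, and Hofmann–Nicholson [HN] recently found infinite families.

The problem list in [Ni] asks whether a finitely presented group can have no stable range. It also asks whether more than one stabilisation is ever needed; compare Dyer [Dy, Problem C]. For the corresponding 4-manifold questions, see [Ni, §1.4].

**Theorem B.** *For every $k\ge0$ there is a finitely presented group $G$ such that the following objects exist for every sufficiently large integer $h$.*

1. *A stably free $\mathbb ZG$-module $P_h$ of rank $h$ such that $P_h\oplus\mathbb ZG^k$ has no free summand of rank $2k+3$.*
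2. *A finite 2-complex $X_h$ with $\pi_1=G$ and $\chi=h$ such that $X_h\vee kS^2$ is not homotopy equivalent to $Y\vee(2k+3)S^2$ for any complex $Y$.*
3. *A closed, smooth, stably parallelisable 4-manifold $M_h$ with $\pi_1=G$ and $\chi=2h$ such that $M_h\#k(S^2\times S^2)$ is not homotopy equivalent to $M'\#(2k+3)(S^2\times S^2)$ for any closed topological 4-manifold $M'$. The manifolds $M_h$ are all stably diffeomorphic.*

Comparing $M_h$ with $M_{h-k-3}\#(k+3)(S^2\times S^2)$ gives the following.

**Corollary C.** *For every $k$ there is a finitely presented group $G$ with the following property. In every sufficiently large even Euler characteristic there are two stably diffeomorphic closed 4-manifolds with fundamental group $G$ that are not homotopy equivalent even after $k$ stabilisations. The analogous statements hold for finite 2-complexes and for stably free $\mathbb ZG$-modules.*

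All our groups are infinite and have torsion. Gruenberg's question for finite groups is not addressed.

### Method

The difficulty is to turn a presentation of a module into a presentation of a group without adding relators. Linear algebra does not control relators in general, as the recent examples of relation gaps show [BBMN].

Our starting point is that, if $c^2=1$, the relation $w(cx)w^{-1}=c$ implies $(cx)^2=1$ for every choice of $w$. If $c$ acts as $-1$ on the coefficients, then $w$ can be chosen to give this relation any linearisation we like. Auxiliary relations can therefore be hidden inside relators that we need anyway. Theorem 3.3 shows that, over suitable Steinberg groups, all the auxiliary relations can be hidden in this way.

The lower bounds come from vector bundles and Steenrod operations, following Swan [Sw] and Raynaud [Ry]. Evans [Ev] earlier applied stably free modules over commutative rings to relation modules.

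**Conventions.** Modules are left modules, elements of free modules are rows, and $[x,y]=xyx^{-1}y^{-1}$. A *∗-ring* is a $\mathbb Z[\frac12]$-algebra with an involution satisfying $(ab)^*=b^*a^*$. On matrices, $*$ denotes the conjugate transpose.

## 2. The group $\Gamma(R)$

Let $R$ be a ∗-ring and let $I=\{1,\dots,15\}$. The Steinberg group $\mathrm{St}(R)$ has generators $x_{ij}(a)$, for $i\ne j$ in $I$ and $a\in R$, and relations

- (S1) $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$;
- (S2) $[x_{ij}(a),x_{kl}(b)]=1$ if $j\ne k$ and $i\ne l$;
- (S3) $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$ if $i\ne l$.

Put $A=M_{30}(R)$. Let $W_0$ be the group of $15\times15$ matrices generated by the even permutation matrices and the coordinate sign changes $s_1,\dots,s_{15}$. Embed it in $A^\times$ by $w\mapsto\operatorname{diag}(w,w)$. Put
$$\theta=\begin{pmatrix}0&I_{15}\\-I_{15}&0\end{pmatrix},\qquad W=\langle W_0,\theta\rangle,\qquad c=\theta^2=-I_{30}.$$

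The finite group $W$ acts on $\mathrm{St}(R)$. The subgroup $W_0$ permutes indices and changes signs as it does on elementary matrices, and $\theta$ sends $x_{ij}(a)$ to $x_{ji}(-a^*)$. Define
$$\Gamma=\Gamma(R)=\mathrm{St}(R)\rtimes W.$$
The involution $c$ is central in $\Gamma$.

The inclusion of $W$ extends to a representation $\Gamma\to A^\times$ with
$$x_{ij}(a)\mapsto\operatorname{diag}(1+aE_{ij},\,1-a^*E_{ji}).$$
Every matrix $\gamma$ in its image satisfies
$$\gamma\theta\gamma^*=\theta.\tag{1}$$
For distinct $i,j,l$, the element $(x_{ij}(a)-1)(x_{jl}(1)-1)$ maps to $\operatorname{diag}(aE_{il},0)$. These matrices and $\theta$ generate $A$, so $\mathbb Z\Gamma\to A$ is onto. Let $J$ be its kernel.

Let $g=(1\,2\cdots15)\theta\in W$. It has order 60, and $g^{30}=c$. In particular, $g-1$ is invertible in $A$.

**Lemma 2.1.** *If $R$ is generated as a ∗-ring by five elements $a_1,\dots,a_5$, then $\Gamma$ is generated by $g$ and one further element $g'$.*

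*Proof.* Put $a_0=\frac12$ and $u=\prod_{j=0}^5x_{9,10+j}(a_j/2)$. The elements
$$(1\,2\,3),\qquad s_4(4\,5\,6\,7\,8)s_4,\qquad s_9u$$
commute and have orders 3, 5 and 2. Let $g'$ be their product. Then $H=\langle g,g'\rangle$ contains all three, as well as $\theta$, $c$ and the 15-cycle.

Hence $H$ contains the alternating group, then $s_4s_5$, then all of $W$, and then $u$. It also contains $u\,s_{10+j}u^{-1}s_{10+j}=x_{9,10+j}(a_j)$. The set of $a$ for which all $x_{ij}(a)$ lie in $H$ is closed under subtraction, multiplication and $*$. It contains $a_0,\dots,a_5$, so it equals $R$. ∎

**Lemma 2.2.** *Let $\mathfrak j\subseteq J$ be a two-sided ideal of $\mathbb Z\Gamma$. Suppose that $\kappa u\in\mathfrak j$ implies $\kappa\in\mathfrak j$ whenever $u$ maps to a unit of $A$. Then $\mathfrak j=J$.*

*Proof.* Taking $u=2$ shows that $\mathbb Z\Gamma/\mathfrak j$ embeds in $\Lambda=(\mathbb Z\Gamma/\mathfrak j)[\frac12]$. We show that $\Lambda\to A$ is injective.

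Apply the hypothesis to the equations $e(1-e)=0$ and $(\lambda-1)(\lambda+1)=0$. This gives two rules in $\Lambda$:

(a) an idempotent that maps to 0 is 0;

(b) an element of square 1 that maps to 1 is 1.

By (a), the commuting idempotents $e_i=(1-s_i)/2$ are orthogonal and sum to 1. If an even permutation $\sigma$ of order two fixes $j$, then $(1-\sigma)e_j/2=0$ by (a). Such permutations generate the stabiliser of $j$ in the alternating group. We may therefore define $e_{ij}=\sigma e_j$ using any even $\sigma$ with $\sigma(j)=i$.

The $e_{ij}$ are matrix units. Thus $\Lambda=M_{15}(\Lambda')$, where $\Lambda'$ is their centraliser. The group $W_0$ is represented by the usual matrices, and $\theta\in\Lambda'$ satisfies $\theta^2=-1$.

The element $x_{ij}(a)$ commutes with $e_l$ for $l\ne i,j$. Since $(s_ix_{ij}(a))^2=1$, rule (b) shows that its $(l,l)$ entry is 1. Thus
$$x_{ij}(a)=1+\alpha(a)e_{ii}+\beta(a)e_{ij}+\gamma(a)e_{ji}+\delta(a)e_{jj}.$$
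The coefficients lie in $\Lambda'$ and, by double transitivity, do not depend on $i,j$.

Now $x_{12}(a)$ commutes with $x_{13}(b)$ and with $x_{32}(b)$. Comparing the $(2,3)$ and $(1,3)$ entries, respectively, gives
$$\gamma(a)\beta(b)=0=\beta(a)\gamma(b).$$
The diagonal entries of $(s_1x_{12}(a))^2=1$ then read $(1+\alpha(a))^2=(1+\delta(a))^2=1$. By (b), $\alpha=\delta=0$.

Relations (S1) and (S3) now show that $\beta$ is additive and multiplicative. Also $\theta\beta(a)\theta^{-1}=-\gamma(a^*)$, so $\beta(R)\theta\beta(R)=0$. The idempotents $\beta(1)$ and $\theta\beta(1)\theta^{-1}$ are orthogonal, and they sum to 1 by (a). Consequently
$$\Lambda''=\sum_{u,v\in\{0,1\}}\theta^u\beta(R)\theta^v$$
is a subring containing $\frac12$, $\theta$, $\beta(R)$ and $\gamma(R)$. Since $\Gamma$ and $\frac12$ generate $\Lambda$, we have $\Lambda''=\Lambda'$.

Finally, the elements $\theta^u\beta(a)\theta^v$ map to $\pm a$ times the four matrix units of $M_2(R)$. So $\Lambda'\to M_2(R)$ is injective. ∎

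The next lemma adapts the theorem of Krstić and McCool [KM] on finite presentability of Steinberg groups.

**Lemma 2.3.** *Let $R$ be finitely presented and let $n\ge1$. There are a finitely presented group $\tilde E$ and a surjection $\tilde E\to A^n\rtimes\mathrm{St}(R)$ such that the preimage $\tilde N$ of $A^n$ is nilpotent and the kernel is $[\tilde N,\tilde N]$.*

*Proof.* Take new disjoint index sets $I_-$ and $I_+$, each of size $30n$. Let $\tilde E$ have generators $x_{ij}(a)$, for $i\in I\cup I_-$, $j\in I\cup I_+$ and $i\ne j$, with relations (S1)–(S3).

The generators with $i\in I_-$ and $j\in I_+$ generate a central subgroup $C$. Killing $C$ leaves the standard presentation of
$$(R^{15\times30n}\oplus R^{30n\times15})\rtimes\mathrm{St}(R),$$
where an elementary matrix $P$ acts by $(v,v')\mapsto(Pv,v'P^{-1})$. Conjugate transposition of $v'$ identifies this module with $A^n$. Thus $\tilde N$ is nilpotent, and $C=[\tilde N,\tilde N]$ by (S3).

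The definition of $\tilde E$ makes sense over any ring. By (S3), a ring relation $f=0$ is imposed by the finitely many group relations $x_{ij}(f)=1$. So it suffices to prove finite presentability over a free ring on finitely many letters.

In that case bilinearity shows that $\tilde E$ is presented by the $x_{ij}(u)$, with $u$ a possibly empty word, subject to (S2) and (S3) for words. Let $E_h$ have the generators with $|u|\le h$, and those relations whose two words have total length at most $h$. We show that $E_h\to E_{h+1}$ is an isomorphism for $h\ge2$. It then follows that $\tilde E=E_2$.

First, (S2) holds for all pairs of generators of $E_h$, by induction on total length. Indeed, if the total length exceeds 2, write one of the generators as $[x_{ip}(u'),x_{pj}(u'')]$, with $u',u''$ nonempty and $p\in I$ different from the four indices involved.

Next, in any group, suppose that $[x,z]=1$ and that $[y,z]$ commutes with $[x,y]$ and with $z$. Then
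$$x[y,z]x^{-1}=[[x,y]y,z]=[y,z]\,[[x,y],z],$$
so $[[x,y],z]=[x,[y,z]]$. For distinct $i,p,q,l$ and $|uv|,|vw|\le h$, this gives
$$[x_{iq}(uv),x_{ql}(w)]=[x_{ip}(u),x_{pl}(vw)].\tag{2}$$

Consider a word of length $h+1$ and a factorisation $uw$ of it into nonempty words. By (2), with $v$ allowed to be empty, the commutator $[x_{ip}(u),x_{pl}(w)]$ depends neither on $p$ nor on the factorisation. Call it $x_{il}(uw)$.

The induction above proves (S2) for this enlarged family. The commutator identity then gives (2) also when $|uvw|=h+1$, $v$ is nonempty, and exactly one of $u,w$ is empty. These are the remaining cases of (S3). We have therefore constructed an inverse $E_{h+1}\to E_h$. ∎

## 3. Presentations with prescribed linearisation

Let $F\to\Gamma$ be a surjection of groups with kernel $N$. Suppose that $c$ lifts to an involution of $F$, which we also call $c$. Put
$$\bar N=N^{ab}/JN^{ab},\qquad L=\ker(N\to\bar N).$$
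Then $\bar N$ is an $A$-module. Write $\bar x$ for the image of $x\in N$.

Say that $x\in N$ has *cost at most $k$* if, for **every** choice of $b_1,\dots,b_k\in\bar N$, there are $r_1,\dots,r_k\in N$ with $\bar r_j=b_j$ whose normal closure in $F$ contains $x$. Cost is subadditive under products, and it is invariant under inversion and conjugation.

**Proposition 3.1.** *Every element of $L$ has finite cost.*

*Proof.* For $w,x\in N$, the element $r=w(cx)w^{-1}c$ lies in $N$, and $\bar r=2\bar w-\bar x$. By varying $w$ we can make $\bar r$ arbitrary. The relation $r=1$ implies $(cx)^2=1$, so $(cx)^2$ has cost at most 1. If $c$ inverts $x$, $y$ and $xy$, then $x$ and $y$ commute. Hence every commutator of two elements of $N$ has cost at most 3.

Let $\mathcal U$ be the group of all functions $N\times N\to N$, modulo the normal subgroup of functions whose values have uniformly bounded cost. By the previous paragraph, $\mathcal U$ is abelian. Conjugation by $F$ therefore makes it a $\mathbb Z\Gamma$-module. Let $\mathfrak h$ be its annihilator, a two-sided ideal.

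For each $\kappa=\sum_i\pm\gamma_i\in\mathbb Z\Gamma$, fix lifts $f_i\in F$ of the $\gamma_i$ and put $x^\kappa=\prod_if_ix^{\pm1}f_i^{-1}$. Applied pointwise, this operation induces multiplication by $\kappa$ on $\mathcal U$.

Suppose that $\kappa u\in\mathfrak h$, where $u$ maps to a unit of $A$. The function
$$y(w,x)=\big((w^ux)^\kappa\big)^{-1}x^\kappa$$
represents $-\kappa u$ times the first coordinate function, so it is zero in $\mathcal U$. Its values therefore have cost at most some $k$ independent of $(w,x)$.

Given $x\in N$ and $b_0,\dots,b_k\in\bar N$, choose $w$ with $u\bar w+\bar x=b_0$, and put $r_0=w^ux$. Then choose lifts $r_1,\dots,r_k$ of $b_1,\dots,b_k$ whose normal closure contains $y(w,x)$. The normal closure of $r_0,\dots,r_k$ contains $r_0^\kappa\,y(w,x)=x^\kappa$. So $x^\kappa$ has cost at most $k+1$ for every $x$, which gives $\kappa\in\mathfrak h$.

Lemma 2.2 now applies to $\mathfrak h\cap J$ and gives $J\subseteq\mathfrak h$. The homomorphism $N\to\mathcal U$ given by constant functions therefore kills $L$. ∎

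We now specify $F$. Let $\Delta\le\Gamma$ be a finitely generated subgroup containing $c$, and suppose that $\Delta,g_1,\dots,g_n$ generate $\Gamma$. Let $F$ be the free product of $\Delta$ with the free group on $y_1,\dots,y_n$. Define
$$\phi:F\to A^n\rtimes\Gamma,\qquad \phi(\delta)=(0,\delta)\ \ (\delta\in\Delta),\qquad\phi(y_i)=(\epsilon_i,g_i),$$
where the $\epsilon_i$ are the standard basis vectors. Let $N$ and $L$ refer to the composite $F\to\Gamma$.

**Lemma 3.2.** *The map $\phi$ induces an isomorphism $F/L\cong A^n\rtimes\Gamma$.*

*Proof.* In $F/L$, every conjugate of $c$ has the form $vc$ with $v\in\bar N$. This is also the conjugate of $c$ by $v/2$. No nonzero element of $\bar N$ commutes with $c$. The centraliser of $c$ is therefore a complement to $\bar N$, and it contains $\Delta$.

Thus $F/L=\bar N\rtimes\Gamma$, with $y_i=(v_i,g_i)$ for some $v_i$. The map $\phi$ kills $L$, is the identity on the complement $\Gamma$, and sends $v_i$ to $\epsilon_i$. The $A$-linear map $\epsilon_i\mapsto v_i$ gives its inverse, since $\Delta$ and the $y_i$ generate $F$. ∎

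**Theorem 3.3.** *Let $R$ be finitely presented, and fix $\Delta,g_1,\dots,g_n$ as above. There is an integer $m_0$ with the following property.*

*Let $f_1,\dots,f_t\in R$, where $t\ge0$. Let $m\ge m_0+t$ and $b_1,\dots,b_m\in A^n$. Put*
$$R'=R/(f_i,f_i^*),\qquad A'=M_{30}(R'),\qquad\mathcal M=(A')^n\Big/\sum_jA'b_j.$$
*Then there are $r_1,\dots,r_m\in F$ such that:*

1. *the first coordinate of $\phi(r_j)$ is $b_j$;*
2. *the image $N_G$ of $N$ in $G=F/\langle\!\langle r_1,\dots,r_m\rangle\!\rangle$ is nilpotent;*
3. *$\phi$ induces an isomorphism $G/[N_G,N_G]\cong\mathcal M\rtimes\Gamma(R')$ taking $N_G$ onto $\mathcal M$.*

*In particular, if $t=0$ and the $b_j$ generate $A^n$, then the $r_j$ normally generate $N$, and $G=\Gamma$.*

*Proof.* Let $F'\le F$ be the preimage of $\mathrm{St}(R)$. It has finite index, so it is finitely generated. Lemmas 2.3 and 3.2 give a surjection $\tilde E\to F'/L$.

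Lift the images of finitely many generators of $\tilde E$ to $F'$. The finitely many relators of $\tilde E$ then evaluate to elements of $L$. Each generator of $F'$ differs from a word in the lifts by an element of $L$. Collect all these elements in a finite set $L_0\subset L$.

In $F/\langle\!\langle L_0\rangle\!\rangle$, the image of $F'$ is a quotient of $\tilde E$, compatibly with the maps to $F'/L$. Hence the image of $N$ is nilpotent, and the image of $L$ is its commutator subgroup. Both facts persist in every further quotient.

Let $m_0$ be the sum of the costs of the elements of $L_0$. It is finite by Proposition 3.1. Choose $r_1,\dots,r_{m_0}$ with $\phi(r_j)=(b_j,1)$ so that their normal closure contains $L_0$. Choose the next $t$ relators with
$$\phi(r_{m_0+i})=(b_{m_0+i},x_{12}(f_i)),$$
and the remaining ones with $\phi(r_j)=(b_j,1)$. Then statements 1 and 2 hold, and
$$G/[N_G,N_G]=(A^n\rtimes\Gamma)/\langle\!\langle\phi(r_1),\dots,\phi(r_m)\rangle\!\rangle.$$

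The commutator of $(b,\gamma)$ with $c$ is $(2b,1)$, whose normal closure is $Ab$. So we have killed exactly the submodules $Ab_j$ and the elements $x_{12}(f_i)$. Killing the latter turns $\Gamma$ into $\Gamma(R')$, and killing their commutators with $A^n$ turns $A^n$ into $(A')^n$. This proves statement 3.

The final assertion holds because a perfect nilpotent group is trivial. ∎

When $\Delta=\langle g\rangle$, the group $G$ has the presentation
$$\langle y_0,y_1,\dots,y_n\mid y_0^{60},r_1,\dots,r_m\rangle.\tag{3}$$

## 4. A vector bundle

All bundles are complex, and $\varepsilon^j$ denotes the trivial bundle of rank $j$. Fix integers $a\ge1$, $b\ge4a$ and $T>b$, and put
$$e=aT,\qquad D=bT,\qquad r=D-e.$$
Let $\mathcal L\subset\varepsilon^e$ be the tautological line bundle over $\mathbb{CP}^{e-1}$. Let $Z$ be the unit sphere bundle of $\mathbb C\oplus\operatorname{Hom}(\mathcal L,\mathbb C^r)$, with fibre coordinates $(z,w)$. It is a closed orientable manifold of dimension $2D-1$.

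On $Z$, define an isometric embedding
$$\Phi=\mathrm{id}_{\mathcal L^\perp}\oplus(z,w):\ \varepsilon^e=\mathcal L^\perp\oplus\mathcal L\longrightarrow\mathcal L^\perp\oplus\mathcal L\oplus\varepsilon^r=\varepsilon^D.$$
Let $\xi$ be the bundle of row vectors annihilated by the $D\times e$ matrix $\Phi$. Equivalently, $\xi$ is the dual of the cokernel of $(z,w):\mathcal L\to\mathcal L\oplus\varepsilon^r$.

The matrix $\Phi$ is constant on the section $z=1$. So $\Phi$ and $\xi$ descend to the space $\bar Z$ obtained by collapsing that section. This space is the suspension of the Thom space of $\operatorname{Hom}(\mathcal L,\mathbb C^r)$. It is the usual stunted quasi-projective space inside a Stiefel manifold [Ja].

**Lemma 4.1.**

1. *On $Z$, the bundle $\xi\oplus\varepsilon^{e-1}$ has no trivial subbundle of rank $2e$.*
2. *On $\bar Z$, there are no bundles $\kappa,\lambda,\eta$ such that $\lambda$ and $\eta$ have rank less than $e$, the bundle $\kappa\oplus\lambda$ is trivial of rank less than $D$, and $\kappa\oplus\varepsilon^j\cong\xi\oplus\eta$ for some $j$.*

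*Proof.* (1) Let $u$ be the first basis vector of $\mathbb C^e$, and put $v=\Phi u:Z\to S^{2D-1}$. The dual of $\xi\oplus\varepsilon^{e-1}$ is $v^\perp$.

Write $\pi$ for orthogonal projection onto $\mathcal L$. Then $v=(u+(z-1)\pi u,\ w\pi u)$. Any unit vector $(v',v'')\ne(u,0)$ has a unique preimage, depending smoothly on it. Indeed, $\mathcal L$ must be $\mathbb C(v'-u)$; then $\pi u\ne0$, and $z$ and $w$ are determined. So $v$ has degree $\pm1$.

Choose a prime $q$ with $e<q<2e$. Since $q>T>b$, it does not divide $D$. If $v^\perp$ had $q-1$ independent sections, then $v$ would lift to the Stiefel manifold of unitary $q$-frames in $\mathbb C^D$.

By Borel–Serre [BS], the mod $q$ cohomology of this Stiefel manifold is exterior on classes $x_j$ of degree $2j-1$, for $D-q<j\le D$. The class $x_D$ is pulled back from a generator on $S^{2D-1}$, and $P^1x_j=(j-1)x_{j+q-1}$. Thus
$$P^1x_{D-q+1}=D\,x_D.$$
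But $D-q+1\le r$, and $Z$ has no odd-degree cohomology below degree $2r+1$. So $x_D$ pulls back to zero on $Z$. This contradicts $\deg v=\pm1$.

(2) Write $\bar Z=\Sigma Y$. Stabilise each bundle $\alpha$ of rank less than $D$ to rank $D-1$, and let $[\alpha]$ be its clutching class in the group $[Y,\mathrm U(D-1)]$. We have $[\alpha\oplus\beta]=[\alpha][\beta]$ whenever the total rank is less than $D$.

The stated isomorphisms would give $[\xi]=[\lambda]^{-1}[\eta]^{-1}$. This class comes from $[Y,\mathrm U(e)]$. Hence $\xi\oplus\varepsilon^{e-1}$ would have a trivial summand of rank $D-1-e\ge2e$. Pulling back to $Z$ contradicts (1). ∎

## 5. Proof of Theorem A

Let $R_0$ be the free ∗-ring on $a_1,\dots,a_5$. Apply Theorem 3.3 to $R_0$, with $\Delta=\langle g\rangle$ and the $(n-1)$-tuple $(g',1,\dots,1)$ from Lemma 2.1. The resulting $m_0$ depends only on $n$. Put
$$p=30(n-1)-1,\qquad s=30(d-1)-1,\qquad\mu=30(m-1),\qquad\nu=\mu+s.$$
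Assume that $m$ is so large that $m-1\ge m_0+p^2$ and $\nu\ge4p$. Use §4 with $a=p$, $b=\nu$ and $T=5\nu$.

**The ring.** Embed $\bar Z$ in $\mathbb R^{4D-1}$. Approximate $\Phi$ by a matrix $\Phi_1$ of polynomials over $\mathbb Z[\frac12,i]$, so closely that the linear homotopy between them consists of injective matrices. The rows annihilated by $\Phi_1$ then form a bundle isomorphic to $\xi$.

Let $\mathcal O_1\subset C(\bar Z)$ be generated over $\mathbb Z[\frac12]$ by $i$, the coordinate functions and $\det(\Phi_1^*\Phi_1)^{-1}$. Then $\Phi_1$ is left invertible over $\mathcal O_1$.

Add an isolated point $x_0$ to $\bar Z$, put $\mathcal O=\mathcal O_1\times\mathbb Z[\frac12]$, and set $\Phi_1(x_0)=\binom0{I_e}$. The algebra $\mathcal O$ is generated by $4D+2\le T^2$ elements.

Define a ∗-homomorphism $\rho:R_0\to M_T(\mathcal O)$ as follows. Send $a_1$ to a cyclic permutation matrix, $a_2$ to $E_{11}$, and $a_3$ to a matrix whose entries generate $\mathcal O$. Send $a_4$ and $a_5$ to 0.

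The subalgebra generated by $a_1,a_2,a_3$ maps onto $M_T(\mathcal O)$. Over this subalgebra, lift $\Phi_1$ to a $\nu\times p$ matrix $B$, and lift a left inverse of $\Phi_1$ to a matrix $B'$. Let $R$ be the quotient of $R_0$ by the $p^2$ entries of $B'B-I_p$ and their adjoints. Then $\rho$ factors through $R$, and the rows $B_1,\dots,B_\nu$ generate $R^p$.

We need one further property:
$$\sum_jz_j\,a_5a_4^{\,j}=0\text{ in }R\quad\Longrightarrow\quad\rho(z_j)=0\text{ for all }j.\tag{4}$$
To prove it, take the free $M_T(\mathcal O)$-module with basis $f_j,f_j'$ for $j\ge0$. Let $a_1,a_2,a_3$ and their adjoints act through $\rho$, and let $a_4^*,a_5^*$ act as zero. Let $a_4,a_5$ act as the module endomorphisms
$$a_4f_j=f_{j+1},\qquad a_5f_j=f_j',\qquad a_4f_j'=a_5f_j'=0.$$
This defines an $R$-module, since the relations of $R$ involve only $a_1,a_2,a_3$ and their adjoints. Applying the sum in (4) to $f_0$ gives $\sum_j\rho(z_j)f_j'$, which proves (4).

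**The group.** Put
$$\mathcal M_0=R^{p+1}\big/\big\langle(B_j,\,a_5a_4^{\,j}):1\le j\le\mu\big\rangle.$$
This module is generated by $s+1$ elements, namely $(0,1)$ and the $(B_j,0)$ with $j>\mu$.

Under the Morita equivalence between $R$ and $A=M_{30}(R)$, it corresponds to an $A$-module $\mathcal M$. The module $\mathcal M$ has a presentation with $n-1$ generators and $m-1$ relations, and it can be generated by $d-1$ elements.

Lift the relations to $M_{30}(R_0)$ and apply Theorem 3.3 with $t=p^2$. By (3), we obtain a group $G$ with $n$ generators and $m$ relators such that
$$G/[N_G,N_G]\cong\mathcal M\rtimes\Gamma(R).$$
This quotient is an image of $A^{d-1}\rtimes\Gamma(R)$, so it has $d$ generators by Lemmas 2.1 and 3.2. Lifts of these generators generate $G$, because a subgroup of the nilpotent group $N_G$ that maps onto its abelianisation is all of $N_G$. Thus $\operatorname{rank}G\le d$.

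**The lower bound.** Let $I_G$ be the augmentation ideal. We claim that
$$A\otimes_{\mathbb ZG}I_G\cong\mathcal M\oplus A.$$
A derivation $\partial$ from $G$ to an $A$-module factors through $\mathcal M\rtimes\Gamma(R)$. Its restriction to $\mathcal M$ is $A$-linear. On $\Gamma(R)$, the relation $\gamma c=c\gamma$ forces $\partial\gamma=\frac12(1-\gamma)\partial c$. Conversely, the linear map and the value $\partial c$ can be chosen freely. Both modules therefore represent derivations of $G$, which proves the claim.

Now take any presentation of $G$ with $k$ generators and $l$ relators. Fox calculus gives an exact sequence
$$A^l\to A^k\to\mathcal M\oplus A\to0.$$
Pass to $R$-modules, and let $H$ be the kernel of the resulting map $R^{30k}\to R^{30}$. We obtain
$$0\to K\to H\to\mathcal M_0\to0,$$
where $K$ has $30l$ generators and $H$ is stably free of rank $h=30(k-1)$.

Apply $\mathbb C^T\otimes_R-$ at the point $x_0$. The module $\mathcal M_0$ becomes a vector space of dimension $(s+1)T$, so $h\ge s+1$. Hence $k\ge d$, and $\operatorname{rank}G=d$.

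Write $\rho_*$ for the functor $C(\bar Z)^T\otimes_R-$, and identify finitely generated projective $C(\bar Z)$-modules with bundles. Let $K_0$ be the kernel of the surjection $R^{s+1}\to\mathcal M_0$ given by the generators above. We claim that $\rho_*K_0\cong\xi$.

The $\mu$ relations and the $s+1$ generators together define a surjection $R^\mu\oplus R^{s+1}\to R^{p+1}$. Its kernel $P$ is a direct summand, and $\rho_*P\cong\xi$. Projection to $R^{s+1}$ maps $P$ onto $K_0$. By (4), $\rho$ kills every coordinate of every element of $\ker(P\to K_0)$. Right exactness now gives $\rho_*K_0\cong\rho_*P$, as claimed.

Schanuel's lemma gives $K\oplus R^{s+1}\cong K_0\oplus H$. Thus $\kappa=\rho_*K$ and $\eta=\rho_*H$ are bundles with
$$\kappa\oplus\varepsilon^{(s+1)T}\cong\xi\oplus\eta.$$

Suppose that $k<n$ and $30l<\nu$. Then $\operatorname{rank}\eta=hT<e$. Also $\kappa\oplus\lambda\cong\varepsilon^{(\nu-1)T}$ for some bundle $\lambda$, whose rank is $(p+s-h)T<e$. This contradicts Lemma 4.1(2).

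So $k<n$ implies $30l\ge\nu=30(m+d-2)-1$, and hence $l\ge m+d-2$. ∎

## 6. Proof of Theorem B

Fix $k$ and put $p=30(k+1)+3$. We need a single finitely presented ring over which the bundles of §4 occur in unbounded rank.

### The ring

We use Baumslag's device [Ba] for obtaining infinitely many commutation relations from finitely many. Write $\alpha_j=\sigma^{-j}\alpha\sigma^j$ and consider the relations
$$\alpha^2=1,\qquad[\sigma,\tau]=1,\qquad[\alpha_0,\alpha_1]=1,\qquad\tau^{-1}\alpha\tau=\alpha_0\alpha_1.\tag{5}$$
They imply that all the $\alpha_j$ commute. Indeed, suppose that those at distance at most $j$ commute. Conjugating $[\alpha_0,\alpha_j]=1$ by $\tau$ then gives $[\alpha_0,\alpha_{j+1}]=1$.

Let $R$ be the ∗-ring generated by a central element $z$, the entries of a $1\times p$ row $Y$, and the entries of $p\times p$ matrices $\alpha,\sigma,\tau,\Pi,Q$, subject to the following relations.

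- The matrices $\alpha,\sigma,\tau$ are unitary and satisfy (5).
- The matrix $\Pi$ is a self-adjoint idempotent commuting with $\alpha$ and $\sigma$.
- With $E=\frac14\Pi(1-\alpha_0)(1-\alpha_1)$ and $H=(1-E)\sigma$,
$$Q=Y^*Y+H^*QH,\qquad E(Q+z^*z)E=E.\tag{6}$$

This ring is finitely presented. We take $G=\Gamma(R)$.

The matrices $E_j=\sigma^{-j}E\sigma^j$ are commuting self-adjoint idempotents, and
$$H^K=\sigma^K(1-E_K)\cdots(1-E_1)\qquad(K\ge1).$$
So the idempotent $E'=EE_K$ satisfies $H^KE'=0$. Iterating the first equation of (6) and substituting in the second gives
$$E'=z^*zE'+\sum_{j=0}^{K-1}(YH^jE')^*(YH^jE').$$
Let $B_K$ be the $(p+K)\times p$ matrix consisting of the block $1-E'+zE'$ followed by the rows $YH^jE'$ for $0\le j<K$. The last identity says that $B_K^*B_K=I_p$.

**Lemma 6.1.** *Let $K\ge3p$ be odd, and let $T$ be sufficiently large. Take $Z$ and $\xi$ from §4 with $a=p-1$ and $b=p-1+K$. There is a ∗-homomorphism $\rho:R\to M_T(C(Z))$ such that the rows annihilated by $\rho(B_K)$ form a bundle isomorphic to $\xi$.*

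*Proof.* Let $\Omega$ be the set of functions $\omega:\mathbb Z/K\to\mathbb F_2$ of even weight. On the Hilbert space $\mathbb C^\Omega$ with orthonormal basis $[\omega]$, put
$$\alpha[\omega]=(-1)^{\omega(0)}[\omega],\qquad\sigma[\omega]=[\omega(\cdot+1)],\qquad\tau[\omega]=[\omega+\omega(\cdot+1)].$$
The map $\tau$ permutes the basis because $K$ is odd, and the relations (5) hold.

Let $\Pi$ be the projection onto the span of the $K$ shifts of $\omega_0=(1,1,0,\dots,0)$. Then $E$ is the projection onto $\mathbb C[\omega_0]$, and $E'=E$.

Take $T\ge\max(|\Omega|,\,p+K)$. Since $pT\ge|\Omega|+e-1$, general position over $\mathbb{CP}^{e-1}$ gives an isometric embedding $\mathcal L\otimes\mathbb C^\Omega\subset\varepsilon^{pT}$. Pull it back to $Z$. Let $\alpha,\sigma,\tau,\Pi$ act on this subbundle as above, and as $1,1,1,0$ on its orthogonal complement.

The image of $E$ is now a copy of $\mathcal L$, and the lines $\sigma^j\mathcal L$ for $0\le j<K$ are mutually orthogonal. Since $r=KT$, we can write $w=(w_0,\dots,w_{K-1})$ with $w_j:\mathcal L\to\mathbb C^T$. Define $Y:\varepsilon^{pT}\to\varepsilon^T$ by $Y\sigma^j|_{\mathcal L}=w_j$, and let $Y$ vanish on the orthogonal complement of these lines.

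The map $H$ preserves that complement and shifts the lines, killing the last one. So $YH^K=0$. Put
$$Q=\sum_{j=0}^{K-1}(YH^j)^*YH^j,$$
and let $z$ act by the coordinate function $z$. The first equation of (6) holds by telescoping. The second is the equation $|w|^2+|z|^2=1$.

This defines $\rho$. Finally, $\rho(B_K)$ is the direct sum of an identity map and $(z,w):\mathcal L\to\mathcal L\oplus\varepsilon^r$. ∎

The group $G$ is finitely generated, by (S1) and (S3). Fix $n$ with $30n\ge p$ such that $G$ is generated by $g$ and $n$ further elements.

For large $m$, put $K=30(m-n)-1$. Adding one zero row to $B_K\oplus I_{30n-p}$ gives a left invertible $30m\times30n$ matrix over $R$. View it as an $m\times n$ matrix $B$ over $A$. Its rows $b_1,\dots,b_m$ generate $A^n$.

Lemma 6.1 gives a continuous family of right $G$-modules $\mathcal W=\mathbb C^{30T}$, parametrised by $Z$, with
$$\ker(B:\mathcal W^m\to\mathcal W^n)\cong\xi\oplus\varepsilon^T.$$
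Here $e=(30(k+1)+2)T$, so $T+30(k+1)T<e$ and $2e\le30(2k+3)T$. Lemma 4.1(1) therefore gives:
$$\xi\oplus\varepsilon^T\oplus\mathcal W^{k+1}\text{ has no subbundle isomorphic to }\mathcal W^{2k+3}.\tag{7}$$

### Modules

Apply Theorem 3.3 with $\Delta=G$, all $g_i=1$, and $t=0$. In this case $N^{ab}$ is the free $\mathbb ZG$-module on the $y_i$, and $\phi$ induces the reduction map $\mathbb ZG^n\to A^n$.

The $r_j$ normally generate $N$, so they define a surjection $\mathbb ZG^m\to\mathbb ZG^n$ lifting $B$. Its kernel $P$ is stably free of rank $m-n$, and
$$\mathcal W\otimes_{\mathbb ZG}P\cong\xi\oplus\varepsilon^T.$$
Part 1 follows from (7).

### 2-complexes

Apply Theorem 3.3 with $\Delta=\langle g\rangle$ and $t=0$. Then (3) is a finite presentation of $G$. Its presentation complex $X$ has $\chi(X)=m-n+1$.

The first coordinate of $\phi$ is a derivation that sends $y_0$ to 0 and $y_i$ to $\epsilon_i$. So the Fox matrix over $A$, with the $y_0$ column deleted, has rows $0,b_1,\dots,b_m$. By the fundamental formula of Fox calculus and the invertibility of $g-1$, the deleted column is a right linear combination of the others. Hence, as bundles over $Z$,
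$$H_2(X\vee kS^2;\mathcal W)\cong\xi\oplus\varepsilon^T\oplus\mathcal W^{k+1}.\tag{8}$$

Each element of $\pi_2(X\vee kS^2)$ is a fixed cellular cycle in the universal cover. It therefore defines a continuous bundle map from $\mathcal W$ to (8).

Suppose that $X\vee kS^2\simeq Y\vee(2k+3)S^2$. Then the last $2k+3$ spheres define a fibrewise injective map from $\mathcal W^{2k+3}$ to (8). This contradicts (7), and proves part 2.

### 4-manifolds

Let $M(X)$ be the boundary of a smooth thickening of $X$ in $\mathbb R^5$. It is closed and stably parallelisable, with fundamental group $G$ and Euler characteristic $2\chi(X)$. Manifolds obtained in this way from finite 2-complexes with the same fundamental group are stably diffeomorphic [KS]; see also [Ni].

Put $M=M(X)\#k(S^2\times S^2)$. Boundary connected sum of the thickening with $k$ copies of $S^2\times D^3$ gives an oriented 5-manifold $V\simeq X\vee kS^2$ with $\partial V=M$. The inclusion $M\subset V$ induces an isomorphism on $\pi_1$.

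The matrix $\Theta=i\theta$ is self-adjoint and satisfies $\Theta^2=1$. Since $\rho$ preserves $*$, equation (1) shows that the hermitian form $\langle u,v\rangle=u\Theta v^*$ on $\mathcal W$ is $G$-invariant. At each point of $Z$, it induces an intersection form on $H_2(M;\mathcal W)$. As for any boundary, this form vanishes identically on
$$\ker\big(H_2(M;\mathcal W)\to H_2(V;\mathcal W)\big).$$

Suppose that $M\simeq M'\#(2k+3)(S^2\times S^2)$. Let $S_j,S_j'\in\pi_2M$ correspond to the two factors of the $j$-th copy of $S^2\times S^2$. For $(u_j)\in\mathcal W^{2k+3}$, consider the class
$$\sum_j\big(u_j\otimes S_j+u_j\Theta\otimes S_j'\big)\in H_2(M;\mathcal W).$$
Up to an overall orientation sign, its self-intersection is
$$\sum_j\big(\langle u_j,u_j\Theta\rangle+\langle u_j\Theta,u_j\rangle\big)=2\sum_j|u_j|^2.$$
Its image in $H_2(V;\mathcal W)$ is therefore nonzero unless all the $u_j$ vanish.

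We have again obtained a continuous, fibrewise injective map from $\mathcal W^{2k+3}$ to the bundle (8). This contradicts (7), and proves part 3. ∎
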